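\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{de}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{problem}[lemma]{Problem}
\newtheorem*{thmn}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathfrak D}
\newcommand{\wall}{\mathfrak d}
\newcommand{\x}{\mathbf x}
\newcommand{\z}{\mathbf z}
\newcommand{\tB}{\widetilde B}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

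\begin{document}

\title[A converse to the Laurent phenomenon]{Intrinsic model for acyclic cluster categories: a converse to the Laurent phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Laurent phenomenon characterises the clusters of an acyclic cluster algebra. It follows that the cluster tilting objects of an acyclic quiver are the principal open algebraic tori of an affine variety. In type $E_6$ this variety has exactly 833 open tori. We deduce that an acyclic cluster algebra has only one cluster structure, and we solve the isomorphism and automorphism problems for these rings. We also show that every exact Lagrangian filling of a Legendrian link of type $ADE$ induces a cluster.
\end{abstract}

\section{Introduction}

Buan--Marsh--Reineke--Reiten--Todorov attached in \cite{BMRRT} a cluster category $\mathcal C_Q$ to every acyclic quiver $Q$. In type $A$ its cluster tilting objects are the triangulations of a polygon, see \cite{CCS}. Lamberti gave in \cite{L} a model by coloured diagonals for the trees $T_{r,s,t}$ and used it to list the 833 cluster tilting objects of type $E_6$. That list is not cut out by a non-crossing condition, and outside Dynkin type the diagonals only reach the transjective component.

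In this paper we look for a space in which the cluster tilting objects are \emph{all} the figures of a given shape, for every $Q$. The space is the spectrum of the cluster algebra, with no further structure, and the figures are algebraic tori.

Let $\A$ be a skew-symmetrisable cluster algebra of geometric type over a field $k$ of characteristic zero. Frozen variables are inverted and are counted as members of every cluster, and we exclude exchange matrices with a zero column. The Laurent phenomenon of Fomin--Zelevinsky says that every element of $\A$ is a Laurent polynomial in every cluster. Our main result is the converse.

\begin{thmn}[\ref{main}]
Let $\A$ be acyclic. Let $z_1,\dots,z_m\in\A$ be algebraically independent and assume that $\A\subseteq k[z_1^{\pm1},\dots,z_m^{\pm1}]$. Then there is a unique cluster $(x_1,\dots,x_m)$ with
$$k[z_1^{\pm1},\dots,z_m^{\pm1}]=k[x_1^{\pm1},\dots,x_m^{\pm1}].$$
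The same holds if $\A$ is locally acyclic and its $g$-vector fan is dense.
\end{thmn}

The first case contains all finite, affine and wild acyclic types. The second contains the connected marked surfaces with at least two marked points on the boundary, and the Grassmannians $Gr_{3,9}$ and $Gr_{4,8}$. In all these cases the cluster variables, the clusters and the mutations can be read off from the commutative ring.

\begin{thmn}[\ref{unique} and \ref{aut}]
An algebra $\A$ as above has only one cluster structure, up to multiplying variables by units and reversing connected components of the exchange matrix. In particular, let $B$ and $B'$ be connected exchange matrices of size at least two, with $B$ acyclic. Then for the coefficient-free algebras:
\begin{itemize}
\item $\A(B)\cong\A(B')$ as $k$-algebras if and only if $B'$ is mutation equivalent to $B$ or $-B$, up to relabelling.
\item $\Aut_k\A(B)=\Hom(\coker B,k^\times)\rtimes\Aut_{\rm cl}\A(B)$, where $\Aut_{\rm cl}$ denotes the group of cluster automorphisms.
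\end{itemize}
\end{thmn}

A second consequence concerns symplectic topology. Casals conjectured in \cite{Ca} that the exact Lagrangian fillings of a Legendrian link of type $ADE$ are counted by the clusters of that type. Enough fillings are known to exist, and the difficulty is the upper bound. The standard invariant of a filling is an open torus in a moduli space of sheaves. We obtain the conjectured number for this invariant.

\begin{thmn}[\ref{fillings}]
For a positive braid of acyclic type, the torus of every orientable embedded exact Lagrangian filling is a cluster torus. In types $E_6$, $E_7$ and $E_8$ the fillings induce exactly $833$, $4160$ and $25080$ tori.
\end{thmn}

We do not prove that two fillings with the same torus are Hamiltonian isotopic. This is what remains of the conjectured count.

The key step holds for every locally acyclic cluster algebra, hence for all Grassmannians. The strategy will be to show that $\z=(z_1,\dots,z_m)$ has the same logarithmic volume form as a cluster, and then the same monomial valuations. These valuations force every monomial in $\z$ to belong to the canonical basis of Gross--Hacking--Keel--Kontsevich.

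\begin{thmn}[\ref{cone}]
Let $\A$ be locally acyclic and let $z_1,\dots,z_m$ be as in the first theorem. Then every monomial in the $z_i$ is a scalar multiple of a theta function. The indices of these theta functions span an $m$-dimensional cone whose interior meets no wall of the scattering diagram.
\end{thmn}

\textbf{Relation to previous work:}
In rank two, the isomorphisms and automorphisms of cluster algebras were determined by Blanc--Dolgachev \cite{BD}, using the birational geometry of surfaces. In higher rank, Cao--Li \cite{CL} proved the unistructurality conjecture of Assem--Schiffler--Shramchenko: the set of cluster variables determines the clusters. Here only the ring is given. Particular pairs of cluster structures on positroid varieties have been compared by categorical methods in \cite{Pr,Wu}. Zhou \cite{Zh} found a log Calabi--Yau variety, related to the Markov quiver, with two inequivalent cluster structures. Open tori in general log Calabi--Yau varieties are discussed by Corti in \cite{Co}.

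We use two ideas from the literature. Gross--Hacking--Keel \cite{GHK} observed that the volume form of a cluster variety determines its tropical points. Cheung--Magee--Mandel--Muller \cite{CMMM} proved that theta functions are valuatively independent. Proposition \ref{indep} is their theorem, and we include a proof of the form we need. March\'e--Simon \cite{MS} used valuations adapted to a basis in a similar spirit, to compute the automorphisms of character varieties of closed surfaces. The new point is that these tools identify the coordinates of an unknown torus.

On the symplectic side, Casals--Gao \cite{CG} proved that every cluster comes from a filling. Theorem \ref{fillings} gives the opposite direction in acyclic type.

\textbf{Organisation of the article:}
Section 2 collects what we need about cluster algebras and theta functions.

In Section 3 we introduce Laurent charts and study their volume forms and valuations.

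In Section 4 we attach a cone to each Laurent chart and prove the main theorem.

In Section 5 we determine isomorphisms and automorphisms.

In Section 6 we return to cluster categories and to type $E$, treat Lagrangian fillings, and state two problems.

\section{Preliminaries}

\subsection{Cluster algebras}\label{ca}
Let $\tB=(b_{ij})$ be an $m\times n$ integer matrix whose top $n\times n$ block $B$ is skew-symmetrisable. Fix positive integers $s_1,\dots,s_n$ with $s_ib_{ij}=-s_jb_{ji}$. We always assume that $\tB$ has no zero column. This property is preserved by mutation.

A cluster $\x=(x_1,\dots,x_m)$ freely generates a field $\F$ over $k$, and $x_{n+1},\dots,x_m$ are frozen. We write $L_\x=k[\x^{\pm1}]$. For $j\le n$, mutation replaces $x_j$ by
$$x_j^*=(M_j^++M_j^-)/x_j,\qquad M_j^\pm=\prod_i x_i^{\max(\pm b_{ij},0)}.$$
We put $\hat y_j=M_j^+/M_j^-$. The cluster algebra $\A$ is generated over $k$ by all clusters and the inverses of the frozen variables. It is contained in the upper cluster algebra $\U=\bigcap_\x L_\x$. It is \emph{acyclic} if the sign pattern of $B$ has no oriented cycle in some seed.

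Unless stated otherwise we assume:
\begin{equation}\tag{H}
\A=\U,\quad\text{and $\A$ is a finitely generated $k$-algebra.}
\end{equation}
Then $\A$ is normal, being an intersection of normal rings. By Muller \cite{Mu1,Mu2}, (H) holds for all locally acyclic cluster algebras, and so for all acyclic ones.

The next observation does not need (H).

\begin{lemma}\label{monoid}
A Laurent monomial $\x^a$ in a cluster lies in $\A$ if and only if $a_1,\dots,a_n\ge0$. The units of $\A$ are the nonzero scalar multiples of Laurent monomials in the frozen variables. Up to units, the irreducible elements of $\A$ that are invertible in $L_\x$ are $x_1,\dots,x_n$.
\end{lemma}
\begin{proof}
In the cluster mutated at $j$, the element $\x^a$ is a Laurent monomial times $(M_j^++M_j^-)^{a_j}$. Since $M_j^+\ne M_j^-$, this is a Laurent polynomial only if $a_j\ge0$. The other claims follow, because a divisor of a unit of $L_\x$ is a scalar multiple of a Laurent monomial.
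\end{proof}

\subsection{Walls and chambers}\label{walls}
Fix an initial seed $(\x,\tB)$. Let $\pi:\R^m\to\R^n$ be the projection to the first $n$ coordinates. For $a\in\R^m$ and $d\in\N^n$ put $\langle a,d\rangle=\sum_{j\le n}s_ja_jd_j$. Notice that $\langle\tB d,d\rangle=0$.

A \emph{wall} of degree $d\ne0$ is a rational polyhedral cone $\wall\subseteq d^\perp$ of dimension $m-1$ which is a union of fibres of $\pi$. Let $\nu_\wall$ be the primitive linear form on $\Z^m$ that is a positive multiple of $\langle-,d\rangle$. Crossing $\wall$ from the positive to the negative side acts on $k[\x^{\pm1}][[y_1,\dots,y_n]]$ by fixing the $y_j$ and sending
$$\x^a\longmapsto \x^a(1+y^d\x^{\tB d})^{\nu_\wall(a)}.$$
These automorphisms lie in the pro-unipotent group whose Lie algebra has the topological basis $\partial_d:\x^a\mapsto\langle a,d\rangle y^d\x^{a+\tB d}$.

By the positivity theorem \cite[Theorem 1.13]{GHKK}, the cluster scattering diagram can be written as a family $\D$ of such walls. Repetitions are allowed, and there are finitely many walls of each degree. A \emph{chamber} is a connected component of the complement of the closure of the union of the walls. We use the following facts from \cite[\S\S1, 2 and 5]{GHKK}.

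\begin{itemize}
\item[(W1)] The family $\D$ contains the initial walls $e_j^\perp$, of degree $e_j$. Every other wall satisfies $\tB d\notin\wall$. In particular, $\tB d\ne0$ for every wall.
\item[(W2)] The product $g$ of the wall crossings along a generic path from $\pi^{-1}(\R^n_{>0})$ to $\pi^{-1}(\R^n_{<0})$ is independent of the path. For $\delta\in\R^m$ there is a unique factorisation $g=g_+g_0g_-$ in which the logarithms of the factors involve only the $\partial_d$ with $\langle\delta,d\rangle$ positive, zero and negative respectively. Modulo any power of $(y_1,\dots,y_n)$, the factor $g_0=g_0(\delta)$ is the product along a small generic translate of a short segment centred at $\delta$ with direction $-(1,\dots,1)$.
\item[(W3)] Each cluster $\x'$ has a \emph{cluster cone} $C_{\x'}$, the preimage under $\pi$ of the simplicial cone spanned by its $g$-vectors. The interiors of these cones are distinct chambers, and the cones form a fan. Mutation replaces a cluster cone by its neighbour across the corresponding facet.
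\end{itemize}

\subsection{Theta functions}
Call $q\in\R^m$ \emph{generic} if its coordinates are linearly independent over $\mathbb Q$. A \emph{broken line} with initial exponent $p\in\Z^m$ and generic endpoint $q$ is a path $(-\infty,0]\to\R^m$ ending at $q$ and having finitely many linear pieces. Each piece has an exponent $a\in\Z^m$ and velocity $-a$, and the first exponent is $p$. On crossing a wall $\wall$ of degree $d$, the exponent changes by the rule
$$a\longmapsto a+t\,\tB d,\qquad t\in\Z,\quad 0\le t\le|\nu_\wall(a)|.$$
This crossing has weight $\binom{|\nu_\wall(a)|}{t}$ and degree $td$. Walls that overlap at the crossing point are treated one after the other, and only finitely many crossings have $t\neq0$. Along a broken line, weights are multiplied and degrees are added. Since $q$ is generic, a path traced backwards from $q$ by these rules avoids all rational subspaces of codimension two.

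Fix a generic $q$ with positive coordinates. Let $\Theta$ be the set of $p\in\Z^m$ that are the initial exponent of only finitely many broken lines ending at $q$. For $p\in\Theta$ the \emph{theta function} is the sum over these lines
$$\vartheta_p=\sum_\gamma \mathrm{weight}(\gamma)\,\x^{\text{final exponent of }\gamma}.$$
The following facts are proved in \cite[\S\S4, 6 and 7]{GHKK}, see also Theorem 0.3 there. We have set the principal coefficients equal to $1$.

\begin{itemize}
\item[(T1)] Each $\vartheta_p$ lies in $\U$. The lattice points of $C_{\x'}$ belong to $\Theta$, and their theta functions are the Laurent monomials in $\x'$ with non-negative exponents on the mutable variables.
\item[(T2)] For $p,p'\in\Theta$ there is a finite expansion
$$\vartheta_p\vartheta_{p'}=\sum_{d\in\N^n}\alpha_d(p,p')\,\vartheta_{p+p'+\tB d},$$
in which all occurring indices lie in $\Theta$. Here $\alpha_d(p,p')$ is the weighted number of pairs of broken lines with initial exponents $p,p'$ and total degree $d$, ending at any chosen generic point close enough to $p+p'+\tB d$. In particular $\alpha_d\ge0$ and $\alpha_0=1$.
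\end{itemize}

The span of the theta functions is therefore an algebra between $\A$ and $\U$. Under (H) it equals $\A$.

\section{Laurent charts and monomial valuations}

\subsection{Laurent charts}

\begin{de}
A \emph{Laurent chart} of $\A$ is a ring $L=k[\z^{\pm1}]$ containing $\A$, where $\z=(z_1,\dots,z_m)$ consists of algebraically independent elements of $\A$.
\end{de}

Each $L_\x$ is a Laurent chart. A Laurent chart equals $\A[1/z_1\cdots z_m]$, so its spectrum is a principal open subset of $\Spec\A$ isomorphic to a split torus.

Conversely, suppose that a localisation $\A[1/f]$ is a Laurent polynomial ring. After a monomial change of its coordinates, $f$ is a scalar multiple of $z_1^\ell$ with $\ell\geq0$. Then $z_1\in\A$ by normality, and $z_1,z_1^Nz_2,\dots,z_1^Nz_m$ lie in $\A$ for large $N$. So Laurent charts are the same as principal open tori.

A \emph{generic weight} is an injective homomorphism $v:\Z^m\to\R$. If $\z$ freely generates $\F$, then
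$$\val^\z_v\Big(\sum_a c_a\z^a\Big)=\min\{v(a):c_a\ne0\}$$
extends to a valuation of $\F$. The minimum is attained at a unique $a$, the \emph{leading exponent}. We will use the following evident fact twice:
\begin{equation}\label{const}
h\in k[\z^{\pm1}],\quad \val_v^\z(h)\ge0\text{ for all generic }v\quad\Longrightarrow\quad h\in k.
\end{equation}

\subsection{The volume form}
Put $\Omega_\z=d\log z_1\wedge\dots\wedge d\log z_m$. Since $M_j^\pm$ does not involve $x_j$, mutation changes $\Omega_\x$ only by a sign. We write $\Omega$ for the form of the initial cluster.

\begin{lemma}\label{regular}
The form $\Omega$ is regular on the smooth locus of $\Spec\A$.
\end{lemma}
\begin{proof}
It suffices to check regularity at a prime $P$ of height one. For this it suffices to find a cluster with no member in $P$.

Suppose there is none. As $\A$ is a normal Noetherian domain, there is $f\in\F$ with a pole at $P$ and at no other prime of height one. Each $L_{\x'}$ is a localisation of $\A$ in which $P$ does not survive, so $f\in L_{\x'}$. Hence $f\in\U=\A$, a contradiction.
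\end{proof}

\begin{lemma}\label{volume}
Let $\z$ freely generate $\F$. Assume that $\A\subseteq k[\z^{\pm1}]$ and that $\Omega$ is regular on $\Spec k[\z^{\pm1}]$. Then:
\begin{itemize}
\item $\Omega=c\,\Omega_\z$ for some $c\in k^\times$.
\item For each generic weight $w$ there is a generic weight $v$ with $\val_w^\z=\val_v^\x$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\Omega=h\,\Omega_\z$, where
$$h=\det\Big(\frac{z_j}{x_i}\frac{\partial x_i}{\partial z_j}\Big).$$
By assumption $h\in k[\z^{\pm1}]$, and $h\ne0$ because $k$ has characteristic zero.

Fix $w$. Let $E$ be the integer matrix whose $i$-th row is the leading exponent of the Laurent polynomial $x_i\in k[\z^{\pm1}]$. The $(i,j)$ entry of the determinant above is $E_{ij}$ plus an element of positive valuation. So $h$ is $\det E$ plus an element of positive valuation. As $w$ is arbitrary, \eqref{const} shows that $h$ is a constant $c$.

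It follows that $\det E=c\ne0$ for every $w$. Therefore $v(a):=\val_w^\z(\x^a)$ is injective on $\Z^m$. Distinct monomials in $\x$ then have distinct values under $\val_w^\z$, and this gives $\val_w^\z=\val_v^\x$.
\end{proof}

By Lemma \ref{regular}, the hypotheses of Lemma \ref{volume} hold for every Laurent chart.

\subsection{Leading exponents of theta functions}
The next result is due to Cheung--Magee--Mandel--Muller \cite{CMMM}. The proof follows their idea that an extremal broken line is taut.

\begin{prop}\label{indep}
For a generic weight $v$, the functions $\vartheta_p$, $p\in\Theta$, have pairwise distinct leading exponents. Hence they form a basis of $\A$, and
$$\val_v^\x\Big(\sum_pc_p\vartheta_p\Big)=\min_{c_p\ne0}\val_v^\x(\vartheta_p).$$
\end{prop}
\begin{proof}
By (T2), $\vartheta_p^\ell-\vartheta_{\ell p}$ has non-negative coefficients for $\ell\ge1$. So
\begin{equation}\label{scale}
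\val_v^\x(\vartheta_{\ell p})\ge\ell\,\val_v^\x(\vartheta_p).
\end{equation}

Suppose that $\vartheta_p$ and $\vartheta_{p'}$ have the same leading exponent. Choose broken lines $\gamma,\gamma'$ ending at $q$, with initial exponents $p,p'$ and with this final exponent. Let $\D_0\subseteq\D$ be a finite family containing all walls at which they bend. Fix an order in which overlapping walls of $\D_0$ are crossed.

List the successive crossings of $\gamma$ with walls of $\D_0$ as $1,\dots,r$, including those where it does not bend. The exponents of $\gamma$ are
$$a_0=p,\qquad a_i=a_{i-1}+t_ib_i,\qquad 0\le t_i\le\nu_i(a_{i-1}).$$
Here $b_i=\tB d_i\ne0$, and $\nu_i$ is the normal form of the $i$-th wall, with its sign chosen so that $\nu_i(a_{i-1})>0$. Recall that $\nu_i(b_i)=0$. Define weights backwards by
$$v_r=v,\qquad v_{i-1}=v_i+\min(0,v_i(b_i))\,\nu_i .$$
Thus $v_{i-1}$ is either $v_i$ or the composition of $v_i$ with the automorphism $a\mapsto a+\nu_i(a)b_i$ of $\Z^m$. So all $v_i$ are generic, and $v_i(b_i)\neq0$.

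Call the $i$-th crossing \emph{taut} if
$$t_i=\begin{cases}0&\text{when }v_i(b_i)>0,\\ \nu_i(a_{i-1})&\text{when }v_i(b_i)<0.\end{cases}$$
At a taut crossing we have $v_i(a_i)=v_{i-1}(a_{i-1})$.

We claim that all crossings are taut. If not, let $i$ be the last one that is not. Move $t_i$ by a small rational amount towards its taut value. Keep $t_1,\dots,t_{i-1}$, and adjust $t_{i+1},\dots,t_r$ successively so that they remain taut. The inequalities $\nu_j(a_{j-1})>0$ persist, and $v(a_r)=v_i(a_i)$ strictly decreases.

Now trace a path backwards from $q$ with the new exponents. The old crossings were transversal and interior to the walls, so the new path meets the same $r$ walls in the same order. We let it run straight through all other walls. Multiplying all exponents and all $t_j$ by a common denominator $\ell$ gives a broken line with initial exponent $\ell p$. Its final exponent has weight less than $\ell\val_v^\x(\vartheta_p)$. Broken lines contribute positive coefficients, so this contradicts \eqref{scale}. The claim follows, and it holds for $\gamma'$ as well.

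Finally, a line with only taut crossings is determined by $q$, $v$, $\D_0$ and its final exponent $a_r$. Indeed, follow the ray $q+\R_{>0}a_r$ to the first wall of $\D_0$. This gives $b_r$ and $\nu_r$. Since $\nu_r(a_{r-1})=\nu_r(a_r)$, tautness gives $t_r$, and so we know $a_{r-1}$ and $v_{r-1}$. Repeat this until the ray meets no further wall of $\D_0$. We conclude that $\gamma=\gamma'$, and so $p=p'$.
\end{proof}

\section{Classification of Laurent charts}

\subsection{The cone of a Laurent chart}
For a Laurent chart $L$ put
$$S_L=\{p\in\Theta:\vartheta_p\text{ is invertible in }L\},$$
and let $C_L\subseteq\R^m$ be the convex cone generated by $S_L$. For the chart of a cluster $\x'$, Lemma \ref{monoid} and (T1) show that $C_L$ is the cluster cone $C_{\x'}$.

\begin{thm}\label{cone}
Assume {\rm(H)} and let $L=k[\z^{\pm1}]$ be a Laurent chart of $\A$.
\begin{enumerate}
\item Every Laurent monomial in $\z$ that lies in $\A$ is a scalar multiple of a theta function.
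\item The cone $C_L$ has dimension $m$, and its interior meets no wall.
\item If $L'\ne L$ is another Laurent chart, then $C_L$ and $C_{L'}$ have disjoint interiors.
\item After rescaling the $z_i$, every theta function is a Laurent polynomial in $\z$ with non-negative rational coefficients.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $f\in\A$ be a Laurent monomial in $\z$. Write $f=\sum c_p\vartheta_p$ and fix $p$ with $c_p\ne0$. Let $w$ be any generic weight, and let $v$ be given by Lemma \ref{volume}. Proposition \ref{indep} gives
$$\val_w^\z(\vartheta_p)=\val_v^\x(\vartheta_p)\ \ge\ \val_v^\x(f)=\val_w^\z(f).$$
Since $\vartheta_p\in\A\subseteq L$, the quotient $\vartheta_p/f$ is a Laurent polynomial in $\z$. By \eqref{const} it is constant.

(2) Let $p,p'\in S_L$. By (1), $\vartheta_p\vartheta_{p'}$ is a multiple of one theta function. By (T2), $\vartheta_{p+p'}$ occurs in it with a positive coefficient. Hence
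\begin{equation}\label{mult}
p+p'\in S_L\qquad\text{and}\qquad\vartheta_p\vartheta_{p'}\in\Z_{>0}\,\vartheta_{p+p'}.
\end{equation}
Rescale the $z_i$ so that $z_i=\vartheta_{p_i}$. For $a\in\N^m$ the monomial $\z^a$ is a positive multiple of $\vartheta_{\sum a_ip_i}$. Distinct monomials are not proportional, so $p_1,\dots,p_m$ are linearly independent. Thus $\dim C_L=m$.

Suppose that a wall $\wall$ of degree $d$ meets the interior of $C_L$. Every rational point of $C_L$ has a positive multiple in $S_L$. We can therefore choose $p,p'\in S_L$ strictly on opposite sides of $d^\perp$, with $p+p'$ in the relative interior of $\wall$. The vector $\tB d$ is parallel to $\wall$. After multiplying $p$ and $p'$ by a large integer, the point $r=p+p'+\tB d$ also lies in the relative interior of $\wall$.

Choose a generic point $q'$ very close to $r$, on the side of $p'$. The ray $q'+\R_{>0}(p+\tB d)$ meets $\wall$ close to $r$. So there is a broken line ending at $q'$ with initial exponent $p$ which bends only at $\wall$, with $t=1$. Pairing it with the straight line of exponent $p'$ shows that $\alpha_d(p,p')>0$. Hence $\vartheta_r$ occurs in $\vartheta_p\vartheta_{p'}$. But $r\ne p+p'$ by (W1), and this contradicts \eqref{mult}.

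(3) Let $r\in S_L$ be interior to $C_L$. Then there are positive integers $\ell,\ell'$ with $\ell r-\ell'(p_1+\dots+p_m)\in S_L$. By \eqref{mult}, the product $z_1\cdots z_m$ divides $\vartheta_r^\ell$ in $\A$. So $L=\A[1/\vartheta_r]$. If the interiors of $C_L$ and $C_{L'}$ meet, one $r$ serves for both charts, and $L=L'$.

(4) Let $r\in\Theta$. For $a\in\N^m$ with large entries, $\z^a\vartheta_r$ is a polynomial in $\z$. Its monomials are positive multiples of distinct theta functions. So its coefficients are non-negative by (T2).
\end{proof}

Every cluster of a second cluster structure on the ring $\A$ gives a Laurent chart. So, under (H) alone, all cluster monomials of any such structure are scalar multiples of theta functions of the first.

\subsection{Chambers in acyclic type}
The next proposition combines known results on quiver moduli and on tilting modules. We give the argument because we need that no semistable representation is invisible in $\D$.

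Let $\delta$ be a real linear form on dimension vectors. Recall that a module $M$ is \emph{$\delta$-semistable} if $\delta(M)=0$ and $\delta(M')\le0$ for all submodules $M'$.

\begin{prop}\label{chambers}
If $B$ is acyclic, every chamber of $\D$ is the interior of a cluster cone.
\end{prop}
\begin{proof}
Walls are unions of fibres of $\pi$, and their images depend only on $B$. So we work in $\R^n$.

\emph{Unfolding.} By \cite[14.1.2]{Lu} there is an acyclic quiver $\widehat Q$ with an automorphism $\sigma$ that has the following properties. The vertex orbits $O_1,\dots,O_n$ have sizes proportional to $1/s_1,\dots,1/s_n$. No arrow joins two vertices of one orbit. The exchange matrix of $\widehat Q$ satisfies $b_{jk}=\sum_{i\in O_j}\hat b_{il}$ for $l\in O_k$. If $B$ is skew-symmetric we take all $s_j=1$ and $\sigma=1$. We identify $\delta\in\R^n$ with the $\sigma$-invariant form that has the value $s_j\delta_j$ on each vertex of $O_j$.

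Let $\widehat\D$ and $\hat g$ be the diagram and the product (W2) for $\widehat Q$. For an acyclic seed, mutating once at each vertex in a suitable order compatible with the arrows gives a path from the positive to the negative orthant that crosses only the initial walls. So $g$ and $\hat g$ are the corresponding ordered products of initial wall crossings. It follows that $\hat g$ commutes with $\sigma$, and that it induces $g$ when we set $x_{\sigma i}=x_i$ and $y_{\sigma i}=y_i$. For $\delta\in\R^n$, uniqueness of the factorisation in (W2) shows that $\hat g_0(\delta)$ also commutes with $\sigma$, and that it induces $g_0(\delta)$.

\emph{Walls and semistable representations.} We claim that $\delta\in\R^n$ lies on a wall of $\D$ if and only if $\widehat Q$ has a nonzero $\delta$-semistable complex representation.

Bridgeland \cite[\S\S10--11]{Br} identifies $\widehat\D$ with the stability scattering diagram. At a general point $\delta'$ of a rational hyperplane, the total wall crossing is
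\begin{equation}\label{framed}
x_i\longmapsto x_i\sum_{e}\chi\big(F(e,i,\delta')\big)\,y^e\x^{\widehat Be}.
\end{equation}
Here $F(e,i,\delta')$ is the moduli space of pairs consisting of a $\delta'$-semistable representation $M$ of dimension vector $e$ and a vector of $M_i$ that lies in no proper $\delta'$-semistable subrepresentation. As $\widehat Q$ is acyclic, this space is smooth and projective and has no odd cohomology, see \cite{ER,KW}. So its Euler characteristic is positive whenever it is nonempty.

Suppose that there is no nonzero $\delta$-semistable representation. For a fixed dimension vector, the existence of a semistable representation is a closed condition on $\delta$. So \eqref{framed} shows that no wall of $\widehat\D$ contains $\delta$. Then $\hat g_0(\delta)=1$, and $g_0(\delta)=1$. More precisely, to any fixed order in $y$, we have $g_0=1$ on a neighbourhood of $\delta$. At a general point of a wall of degree $d$, however, $g_0$ is nontrivial to order $|d|$, since overlapping walls cannot cancel. Hence $\delta$ lies on no wall of $\D$.

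Conversely, suppose that there is a nonzero $\delta$-semistable representation. Then there is a $\delta$-stable one $M$, say of dimension vector $e$. It remains stable at all points of $e^\perp$ close to $\delta$. At these points $F(e,i,\delta')\ne\emptyset$ for each $i$ with $M_i\neq0$. So the short segment in (W2) crosses a wall of $\widehat\D$ of total degree at most $|e|$. It crosses all walls in the same direction. Therefore the lowest nonconstant term of
$$\hat g_0(\delta)\Big(\prod_ix_i\Big)\Big/\prod_ix_i$$
is a nonempty sum of monomials with positive coefficients. This term survives the identification of variables. Hence $g_0(\delta)\ne1$, and $\delta$ lies on a wall of $\D$. The claim is proved.

\emph{Connectedness.} The existence of a semistable representation does not depend on the algebraically closed ground field, by the Harder--Narasimhan recursion \cite{Re}. Let $\Lambda$ be the subalgebra of $\overline{\mathbb F}_2\widehat Q$ fixed by the Frobenius map twisted by $\sigma$. This is a hereditary $\mathbb F_2$-algebra with $n$ simple modules, and $\Lambda\otimes\overline{\mathbb F}_2=\overline{\mathbb F}_2\widehat Q$, see \cite{DD}. For $\sigma$-invariant $\delta$, semistability is preserved by extension and by restriction of scalars, since Harder--Narasimhan filtrations are unique. So the union of the walls of $\D$ is the set of $\delta$ for which $\Lambda$ has a nonzero $\delta$-semistable module.

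By Asai \cite{As}, the components of the complement of the closure of this set are the open cones of the basic two-term silting complexes of $\Lambda$. As $\Lambda$ is hereditary, these correspond to its cluster tilting objects, and two objects related by a mutation give cones with a common facet. Any two cluster tilting objects of a hereditary artin algebra are related by mutations, see \cite{BMRRT} for quivers and Hubery \cite{Hu} in general. So every chamber is reached from the positive one by crossing finitely many facets. By (W3), it is the interior of a cluster cone.
\end{proof}

\subsection{The converse to the Laurent phenomenon}

\begin{thm}\label{main}
Assume one of the following:
\begin{itemize}
\item $\A$ is acyclic;
\item $\A$ satisfies {\rm(H)}, and the union of the cluster cones is dense.
\end{itemize}
Then $\x\mapsto L_\x$ is a bijection from the clusters of $\A$ to its Laurent charts.
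\end{thm}
\begin{proof}
Distinct clusters have distinct cones, so the map is injective. Let $L$ be a Laurent chart. By Theorem \ref{cone}(2), the interior of $C_L$ is nonempty and meets no wall. We claim that it meets the interior of a cluster cone $C_{\x'}$. In the first case we start from an acyclic seed and apply Proposition \ref{chambers}. In the second case this is immediate. Now Theorem \ref{cone}(3) gives $L=L_{\x'}$.
\end{proof}

The second case applies to connected marked surfaces with at least two marked points on the boundary, by \cite{Mu1,Yu}. It applies to the open positroid strata of $Gr_{3,9}$ and $Gr_{4,8}$, by \cite{MuS,PY}.

\subsection{Open tori}
Often one need not assume that the $z_i$ lie in $\A$.

\begin{cor}\label{tori}
Let $\A$ be as in Theorem \ref{main}, and assume that $\A$ is smooth and factorial. If $\z$ freely generates $\F$ and $\A\subseteq k[\z^{\pm1}]$, then $k[\z^{\pm1}]=L_{\x'}$ for a cluster $\x'$. In particular, every open subset of $\Spec\A$ isomorphic to a split torus is a cluster torus.
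\end{cor}
\begin{proof}
Consider the birational morphism $\iota:\Spec k[\z^{\pm1}]\to\Spec\A$. By Lemma \ref{regular}, $\Omega$ is regular on $\Spec\A$, so its pullback is regular. By Lemma \ref{volume}, the pullback vanishes nowhere. So $\iota$ is \'etale, and by Zariski's main theorem it is an open immersion. Its image is affine, so the complement has pure codimension one. As $\A$ is factorial, the image is a principal open set. Hence $k[\z^{\pm1}]$ is a Laurent chart, and Theorem \ref{main} applies.
\end{proof}

A locally acyclic cluster algebra is smooth and factorial if the rows of $\tB$ span $\Z^n$, see \cite{Mu1,CaK}. This covers principal coefficients. It also covers the coefficient-free types $A_{2l}$, $E_6$, $E_8$ and $F_4$, where $\det B=1$.

\begin{rem}
Factoriality cannot be dropped from Corollary \ref{tori}. The Kronecker cluster algebra over $\C$ has the relations $x_1x_1^*=1+x_2^2$ and $x_2x_2^*=1+x_1^2$. Put $u=(1+\sqrt{-1}\,x_2)/x_1$. Then $x_1^*=u(1-\sqrt{-1}\,x_2)$, so $\A\subseteq\C[u^{\pm1},x_2^{\pm1}]$. In this ring $x_2$ is invertible, but neither $x_1$ nor $x_1^*$ is. So it is not the chart of a cluster.
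\end{rem}

\section{Isomorphisms of cluster algebras}

\subsection{Uniqueness of the cluster structure}

\begin{thm}\label{unique}
Let $\A$ be as in Theorem \ref{main}. Let $\A'$ be any cluster algebra as in Section \ref{ca}, not assumed to satisfy {\rm(H)}, and let $\varphi:\A'\to\A$ be an isomorphism of $k$-algebras. Then the two algebras have the same numbers of mutable and of frozen variables. For every seed $(\x',\tB')$ of $\A'$ there is a suitably labelled seed $(\x,\tB)$ of $\A$ with
$$\varphi(x_j')\in\A^\times x_j,\qquad \varphi(\hat y_j')=\hat y_j^{\,\varepsilon_j},\qquad b'_{ij}=\varepsilon_jb_{ij}\qquad(1\le i,j\le n).$$
The signs $\varepsilon_j$ are constant on the connected components of $B$. The resulting map on clusters is a bijection that commutes with mutation.
\end{thm}
\begin{proof}
By the Laurent phenomenon for $\A'$, the ring $\varphi(L_{\x'})$ is a Laurent chart of $\A$. So it equals $L_\x$ for a unique cluster $\x$. By Lemma \ref{monoid}, $\varphi$ matches the mutable variables of $\x'$ and $\x$ up to units. Both algebras have dimension $m$, so the numbers of frozen variables agree too.

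Apply the same argument to the mutation of $\x'$ at $j$. We get a cluster different from $\x$ that contains, up to units, all $x_i$ with $i\ne j$. Its cone shares the corresponding facet with $C_\x$, so by (W3) it is the mutation of $\x$ at $j$. Multiplying the two exchanged variables gives
$$\varphi(M_j'^+)+\varphi(M_j'^-)=u\,(M_j^++M_j^-),\qquad u\in\A^\times.$$
On each side the two summands are non-proportional units of $L_\x$. So they agree in one of the two orders, and $\varphi(\hat y'_j)=\hat y_j^{\,\varepsilon_j}$.

Comparing the exponents of the mutable variables gives $b'_{ij}=\varepsilon_jb_{ij}$. If $b_{ij}\ne0$, then $b_{ij}b_{ji}$ and $b'_{ij}b'_{ji}$ are both negative, so $\varepsilon_i=\varepsilon_j$. The map on clusters is injective, and it is surjective because its image is closed under mutation.
\end{proof}

So, up to scalars and the signs $\varepsilon_j$, every ring isomorphism is a quasi-isomorphism in the sense of Fraser \cite{Fr}.

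\subsection{Automorphism groups}
Let $\A(B)$ denote the cluster algebra with $\tB=B$. Let $\Aut_{\rm cl}\A(B)$ be the group of automorphisms that send clusters to clusters and commute with mutation, see \cite{ASS}.

\begin{thm}\label{aut}
Let $B$ and $B'$ be connected skew-symmetrisable matrices of size at least two, and assume that $\A(B)$ is as in Theorem \ref{main}.
\begin{itemize}
\item $\A(B)\cong\A(B')$ if and only if $B'$ is mutation equivalent to $B$ or $-B$, up to relabelling.
\item $\Aut_k\A(B)=\Hom(\coker B,k^\times)\rtimes\Aut_{\rm cl}\A(B)$.
\end{itemize}
\end{thm}
\begin{proof}
The first claim follows from Theorem \ref{unique}, since $B$ and $-B$ give the same exchange relations.

For the second, notice that all exchange relations are homogeneous for the grading by $\coker B$ in which $\deg x_i=e_i$. So $\Hom(\coker B,k^\times)$ acts faithfully and rescales every cluster variable. Conversely, if an automorphism sends each $x_i$ to $\lambda_ix_i$ with $\lambda_i\in k^\times$, then it fixes each $\hat y_j$ by Theorem \ref{unique}. Hence $\lambda\in\Hom(\coker B,k^\times)$. This group is therefore the kernel of the action on cluster variables up to scalars. It is normal, and it meets $\Aut_{\rm cl}\A(B)$ trivially.

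Now let $\varphi$ be any automorphism. The units of $\A(B)$ are the nonzero scalars. So Theorem \ref{unique} gives $\varphi(x_i)\in k^\times x_i'$ for a cluster $\x'$ with exchange matrix $\pm B$. The assignment $x_i\mapsto x_i'$ extends to a cluster automorphism $\psi$, and $\psi^{-1}\varphi$ rescales each $x_i$.
\end{proof}

\section{Applications and further directions}

From now on $k=\C$.

\subsection{A model for the cluster category}
Let $Q$ be a connected acyclic quiver with $n\ge2$ vertices, for instance an orientation of $T_{r,s,t}$. Let $X_Q$ be the spectrum of its coefficient-free cluster algebra. By \cite{BFZ}, this is the subvariety of $\C^{2n}$ with equations
$$x_jx_j^*=\prod_{i\to j}x_i+\prod_{j\to i}x_i,\qquad 1\le j\le n.$$

\begin{cor}\label{model}
The variety $X_Q$ has the following properties.
\begin{itemize}
\item The basic cluster tilting objects of $\mathcal C_Q$ correspond bijectively to the principal open subsets of $X_Q$ isomorphic to $(\C^\times)^n$.
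\item The indecomposable rigid objects correspond bijectively to the irreducible regular functions, up to scalars, that have no zero on at least one of these tori.
\item Two such objects $M,N$ satisfy $\Ext^1(M,N)=0$ if and only if one of these tori contains no zero of either function.
\end{itemize}
\end{cor}
\begin{proof}
By \cite{CK}, indecomposable rigid objects correspond to cluster variables, and basic cluster tilting objects correspond to clusters. By \cite{BMRRT}, every basic rigid object is a summand of a cluster tilting object. Now apply Theorem \ref{main} and Lemma \ref{monoid}.
\end{proof}

Consider type $E_6$. By Corollary \ref{tori}, the smooth affine sixfold $X_{E_6}$ has exactly 833 Zariski open subsets isomorphic to $(\C^\times)^6$. The complement of each is a union of six prime divisors. Altogether 42 divisors occur, one for each coloured diagonal of the heptagon in \cite{L}. Six diagonals form a cluster configuration precisely when the complement of their divisors is a torus. In the same way there are exactly 25080 open tori in type $E_8$ and exactly 105 in type $F_4$.

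The groups $\Aut_{\rm cl}$ of type $E$ are computed in \cite{ASS}. Writing $\mathrm{Dih}_l$ for the dihedral group of order $2l$, Theorem \ref{aut} gives the full automorphism groups of the varieties:
$$\Aut X_{E_6}=\mathrm{Dih}_{14},\qquad\Aut X_{E_7}=\C^\times\rtimes\mathrm{Dih}_{10},\qquad\Aut X_{E_8}=\mathrm{Dih}_{16}.$$
The rotations are the powers of the Auslander--Reiten translation. So the symmetries of the two-coloured heptagon, the 10-gon and the 16-gon of \cite{L} account for all automorphisms, apart from the scaling in type $E_7$.

\subsection{Lagrangian fillings}
Let $\beta$ be a positive braid and let $\Lambda_\beta$ be its Legendrian rainbow closure in the standard contact three-sphere, with one marked point on each component. Let $X_\beta$ be the associated moduli space of decorated sheaves of microlocal rank one. We use the following known facts, see \cite{CG} and \cite{GSW,CGGLSS}.

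\begin{itemize}
\item The variety $X_\beta$ is affine, and its product with a torus is an open subset of an affine space. So it is smooth and factorial.
\item The ring $\C[X_\beta]$ is a cluster algebra with invertible frozen variables. Its mutable quiver $Q_\beta$ is the brick quiver of $\beta$.
\item Every orientable embedded exact Lagrangian filling $\Sigma$ of $\Lambda_\beta$ determines an open torus $T_\Sigma\subseteq X_\beta$. This torus is invariant under Hamiltonian isotopy.
\item Every cluster torus is of the form $T_\Sigma$. This is the main theorem of \cite{CG}.
\end{itemize}

\begin{thm}\label{fillings}
Assume that $Q_\beta$ is connected, has at least two vertices, and is mutation equivalent to an acyclic quiver. Then the tori of fillings of $\Lambda_\beta$, the open tori of $X_\beta$ and the cluster tori of $X_\beta$ form the same set. In types $A_n$, $D_n$, $E_6$, $E_7$ and $E_8$ this set has respectively
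$$\frac1{n+2}\binom{2n+2}{n+1},\qquad\frac{3n-2}{n}\binom{2n-2}{n-1},\qquad833,\qquad4160,\qquad25080$$
elements.
\end{thm}
\begin{proof}
By the facts above, every cluster torus is the torus of a filling, and the torus of a filling is open. Corollary \ref{tori} shows that every open torus is a cluster torus. The numbers of clusters are those of \cite{FZ}.
\end{proof}

No assumption is made on how the filling is constructed. In particular, it need not be decomposable or come with compressing discs. For these braids the count conjectured in \cite{Ca} is now equivalent to a positive answer to the following question.

\begin{problem}
Are two fillings of a Legendrian link of type $ADE$ with the same torus Hamiltonian isotopic?
\end{problem}

\subsection{Beyond acyclic type}
Theorem \ref{cone} holds for all locally acyclic cluster algebras, while Theorem \ref{main} needs information on the chambers. A positive answer to the next question would extend Theorems \ref{main} and \ref{unique}, with the same proofs, to all Grassmannians and braid varieties.

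\begin{problem}
Let $\A$ be locally acyclic. Is every chamber of its scattering diagram the interior of a cluster cone?
\end{problem}

\begin{thebibliography}{99}

\bibitem{As} S. Asai, \emph{The wall-chamber structures of the real Grothendieck groups}, Adv. Math. 381 (2021).

\bibitem{ASS} I. Assem, R. Schiffler, V. Shramchenko, \emph{Cluster automorphisms}, Proc. Lond. Math. Soc. 104 (2012).

\bibitem{BFZ} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem{BD} J. Blanc, I. Dolgachev, \emph{Automorphisms of cluster algebras of rank 2}, Transform. Groups 20 (2015).

\bibitem{Br} T. Bridgeland, \emph{Scattering diagrams, Hall algebras and stability conditions}, Algebr. Geom. 4 (2017).

\bibitem{BMRRT} A. Buan, R. Marsh, M. Reineke, I. Reiten, G. Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. 204 (2006).

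\bibitem{CCS} P. Caldero, F. Chapoton, R. Schiffler, \emph{Quivers with relations arising from clusters ($A_n$ case)}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{CK} P. Caldero, B. Keller, \emph{From triangulated categories to cluster algebras II}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).

\bibitem{CaK} P. Cao, B. Keller, F. Qin, \emph{The valuation pairing on an upper cluster algebra}, J. Reine Angew. Math. 806 (2024).

\bibitem{CL} P. Cao, F. Li, \emph{Unistructurality of cluster algebras}, Compos. Math. 156 (2020).

\bibitem{Ca} R. Casals, \emph{Lagrangian skeleta and plane curve singularities}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{CG} R. Casals, H. Gao, \emph{A Lagrangian filling for every cluster seed}, Invent. Math. 237 (2024).

\bibitem{CGGLSS} R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, \emph{Cluster structures on braid varieties}, J. Amer. Math. Soc. 38 (2025).

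\bibitem{CMMM} M.-W. Cheung, T. Magee, T. Mandel, G. Muller, \emph{Valuative independence and cluster theta reciprocity}, preprint (2025).

\bibitem{Co} A. Corti, \emph{Cluster varieties and toric specializations of Fano varieties}, preprint (2023).

\bibitem{DD} B. Deng, J. Du, \emph{Frobenius morphisms and representations of algebras}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{ER} J. Engel, M. Reineke, \emph{Smooth models of quiver moduli}, Math. Z. 262 (2009).

\bibitem{FZ} S. Fomin, A. Zelevinsky, \emph{$Y$-systems and generalized associahedra}, Ann. of Math. 158 (2003).

\bibitem{Fr} C. Fraser, \emph{Quasi-homomorphisms of cluster algebras}, Adv. in Appl. Math. 81 (2016).

\bibitem{GSW} H. Gao, L. Shen, D. Weng, \emph{Augmentations, fillings, and clusters}, Geom. Funct. Anal. 34 (2024).

\bibitem{GHK} M. Gross, P. Hacking, S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

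\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{Hu} A. Hubery, \emph{The cluster complex of an hereditary artin algebra}, Algebr. Represent. Theory 14 (2011).

\bibitem{KW} A. King, C. Walter, \emph{On Chow rings of fine moduli spaces of modules}, J. Reine Angew. Math. 461 (1995).

\bibitem{L} L. Lamberti, \emph{Combinatorial model for the cluster categories of type E}, arXiv:1403.0549.

\bibitem{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{MS} J. March\'e, C.-L. Simon, \emph{Automorphisms of character varieties}, Ann. H. Lebesgue 4 (2021).

\bibitem{Mu1} G. Muller, \emph{Locally acyclic cluster algebras}, Adv. Math. 233 (2013).

\bibitem{Mu2} G. Muller, \emph{$\mathcal A=\mathcal U$ for locally acyclic cluster algebras}, SIGMA 10 (2014).

\bibitem{MuS} G. Muller, D. Speyer, \emph{Cluster algebras of Grassmannians are locally acyclic}, Proc. Amer. Math. Soc. 144 (2016).

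\bibitem{PY} P.-G. Plamondon, T. Yurikusa, with an appendix by B. Keller, \emph{Tame algebras have dense $g$-vector fans}, Int. Math. Res. Not. (2023).

\bibitem{Pr} M. Pressland, \emph{Quasi-coincidence of cluster structures on positroid varieties}, preprint (2023).

\bibitem{Re} M. Reineke, \emph{The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli}, Invent. Math. 152 (2003).

\bibitem{Wu} Y. Wu, \emph{Quasi-equivalence of relabeled positroid cluster structures}, arXiv:2609.30637.

\bibitem{Yu} T. Yurikusa, \emph{Density of $g$-vector cones from triangulated surfaces}, Int. Math. Res. Not. (2020).

\bibitem{Zh} Y. Zhou, \emph{Cluster structures and subfans in scattering diagrams}, SIGMA 16 (2020).

\end{thebibliography}

\end{document}
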